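\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\hj}{\hat\jmath}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spa}{span}

\begin{document}

\begin{center}
{\Large\bf Euler equations and finite-dimensionality of the space\\[2mm] of ballistic waves in generic Newtonian chains}

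\bigskip
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
It is an old question whether Newton's equations, on their own, produce the equations of fluid dynamics. For non-integrable systems at fixed density, existing derivations either add noise to the dynamics or assume an ergodic hypothesis. We give a derivation that does neither. We consider one-dimensional chains of identical triatomic molecules, with a smooth potential inside each molecule and a smooth potential between neighbours. For a generic choice of the two potentials, in the sense of Baire, we prove that the conserved densities follow the nonlinear compressible Euler equations for as long as the solution stays smooth. For the same potentials, and in every Gibbs state, we prove that the Hilbert space of extensive conserved charges is three-dimensional, spanned by length, momentum and energy. Hydrodynamic projection onto these charges, and the closed linearised Euler equations, follow. The Hamiltonian is deterministic, homogeneous, of finite range, and independent of the scale. The proof shows that small-scale features of the potential, met only in rare configurations, are enough to relax every state close to equilibrium.

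\tableofcontents

\section{Introduction}

Matter is made of particles that obey reversible equations of motion, yet its large-scale motion is described by a few fields. When a rod is slowly compressed at one end, a wave runs along it, and the shape of this wave can be predicted from the equation of state alone. The accepted explanation is that each small portion of the rod forgets everything about its past except its length, momentum and energy. The conservation laws for these three quantities then close, and become the Euler equations.

Turning this explanation into a theorem is a part of Hilbert's sixth problem, formulated in its modern form by Morrey \cite{Morrey}; see \cite{Spohn}. Olla, Varadhan and Yau \cite{OVY} derived the Euler equations after adding a weak conservative noise to a Hamiltonian dynamics. For anharmonic chains with noise, the nonlinear and linearised equations were obtained in \cite{EO} and \cite{OX}. The quantum result \cite{NY} has no noise, but assumes ergodicity. Deterministic results exist for solvable systems, such as hard rods \cite{BDS} and disordered harmonic chains \cite{BHO}. Deng, Hani and Ma \cite{DHM} obtained the Euler equations of an ideal gas from hard spheres, through the Boltzmann equation, in a limit where the density goes to zero. We know of no derivation for a fixed, non-integrable Hamiltonian at fixed density. Recent discussions of chains are found in \cite{CD,PR}.

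Here we give such a derivation, for a residual set of smooth finite-range Hamiltonians.

\subsection{Euler equations and the space of conserved charges}

Doyon \cite{Doyon} separated the linearised problem into two parts. The first is model-independent: at the Euler scale, correlations project onto a Hilbert space $\mathcal Q_0$ of extensive conserved charges. This is proved in \cite{Doyon} and extended in \cite{AD}. The second part is to determine $\mathcal Q_0$, and its finite-dimensionality in non-integrable systems is singled out in \cite[Sect.~9]{Doyon} as perhaps the most important remaining problem. Proofs that there is no further strictly local charge, such as \cite{Shiraishi}, do not settle it, as an element of $\mathcal Q_0$ is only required to be square summable. The nonlinear problem calls for more, namely control of stationary states at a finite distance from equilibrium.

We prove two statements for generic chains of molecules. Theorem \ref{thmeuler} is the hydrodynamic limit to the nonlinear Euler equations. Theorem \ref{thmcharges} says that $\dim\mathcal Q_0=3$ in every Gibbs state, and gives the linearised equations. As with the theorems on generic ergodicity of homeomorphisms \cite{OU} and of polygonal billiards \cite{KMS}, the results do not decide any explicitly given potential.

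The proof has three ingredients. First, we show that random collisions inside a molecule force local equilibrium even if they act only when its shape lies in a small, arbitrarily remote region. This need only be shown for states close to equilibrium. Second, such collisions are imitated, on a finite ring and for a finite time, by many small smooth bumps in the molecular potential. Third, we pass from a finite ring to an arbitrarily long one. The usual light-cone bounds are of no help in this step, since they deteriorate as the bumps shrink. Instead we make the force between molecules exactly constant on some short intervals, which repeatedly cuts the chain into independent pieces. All modifications take place far out in configuration space, so they are small in the topology of smooth convergence on compact sets.

Several tools are borrowed. We use Yau's relative entropy method \cite{Yau}, and the route of Fritz, Funaki and Lebowitz \cite{FFL} from symmetries of the momenta to the Gibbs property. Spreading a local noise along a chain by Lie brackets is familiar from \cite{EPR}. The imitation of collisions follows Gallavotti's argument for the Lorentz gas \cite{Gallavotti,SpohnLorentz}; see \cite{DR} for the role of recollisions in a force field. The splitting into independent pieces is in the spirit of Sinai's cluster dynamics \cite{Sinai}.

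Section \ref{secmodel} describes the chains and Section \ref{secresults} states the results. Section \ref{seccrit} reduces both theorems to the smallness of two quantities. Section \ref{secnoise} studies the dynamics with random collisions, Section \ref{secdet} imitates it deterministically, and Section \ref{seccone} provides the light cone. The theorems are proved in Section \ref{secproofs} and discussed in Section \ref{secdisc}.

\section{Chains of molecules and their thermodynamics}\label{secmodel}

\subsection{Dynamics}

Particles of unit mass on a line are labelled by consecutive integers $i$. We write $p_i$ for the momentum of particle $i$, and $s_i\in\R$ for the position of particle $i+1$ relative to it. Molecule $x$ consists of the particles $3x+1,3x+2,3x+3$. Its shape is $\rho_x=(s_{3x+1},s_{3x+2})$, and its link to the next molecule is $r_x=s_{3x+3}$. The \emph{cell} $x$ carries the variable
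\[
\xi_x=(\rho_x,r_x,p_{3x+1},p_{3x+2},p_{3x+3})\in\R^6 .
\]
A function is \emph{local} if it depends on finitely many cells, and $\iota_x$ is the shift by $x$ cells. For a pair of potentials $\Phi=(U,V)$, the Hamiltonian and the equations of motion are
\begin{gather}
H=\sum_i\frac{p_i^2}2+\cU,\qquad \cU=\sum_x\big(U(\rho_x)+V(r_x)\big),\notag\\
\dot s_i=p_{i+1}-p_i,\qquad \dot p_i=\cU_i-\cU_{i-1},\label{newton}
\end{gather}
where $\cU_i=\p\cU/\p s_i$. We solve \eqref{newton} on rings of $N$ cells, $x\in\Z/N\Z$. On the infinite chain we only use the generator $L$, acting on local functions.

Fix $K\geq3$. Let $\cP$ be the set of $(U,V)\in C^\infty(\R^2)\times C^\infty(\R)$ such that
\begin{equation}\label{class}
U(\rho)\geq\frac{|\rho|^2}K-K,\quad V(r)\geq\frac{r^2}K-K,\quad |V'(r)|\leq K(1+|r|),\quad U,V\leq K\text{ on the closed unit ball}.
\end{equation}
It carries the usual topology of uniform convergence of all derivatives on compact sets. As a closed convex subset of a Fr\'echet space, $\cP$ is a Baire space. On a given compact set, any pair of smooth functions agrees with an element of $\cP$ when $K$ is large enough. By energy conservation, the flow on each ring exists for all times.

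The densities of length, momentum and energy, and their currents, are functions of a single cell:
\[
q=(s_1+s_2+s_3,\ p_1+p_2+p_3,\ e),\qquad j=-\big(p_3,\ V'(s_3),\ p_3V'(s_3)\big),
\]
with $e=(p_1^2+p_2^2+p_3^2)/2+U(s_1,s_2)+V(s_3)$. Writing $q_x=\iota_xq$, $j_x=\iota_xj$ and $\kappa_x=(r_x,0,V(r_x))$, we have
\begin{equation}\label{cont}
\frac{\dd}{\dd t}\big(q_x-\kappa_x+\kappa_{x-1}\big)=j_{x-1}-j_x .
\end{equation}

\subsection{Gibbs states}

Let $\lambda=(\beta P,-\beta v,\beta)\in\R^2\times(0,\infty)$, where $P$ is the pressure, $v$ the velocity and $\beta$ the inverse temperature. In the Gibbs state $\nu_\lambda$ the cells are independent, with density $\re^{-\lambda\cdot q}/\mathcal Z(\lambda)$. We use the same symbol for any number of cells. This state is invariant under \eqref{newton}. Set
\[
\mathsf q(\lambda)=\nu_\lambda(q),\qquad \mathsf j(\lambda)=\nu_\lambda(j)=(-v,P,Pv)=\nabla_\lambda(\lambda_1\lambda_2/\lambda_3).
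\]
The matrices $\mathsf C=-\p\mathsf q/\p\lambda=\Cov(q,q)$ and $\mathsf B=-\p\mathsf j/\p\lambda=\Cov(j,q)$ are both symmetric. The flux Jacobian is $\mathsf A=\mathsf B\mathsf C^{-1}$, and the projected current is
\[
\hj_\lambda=j-\mathsf j(\lambda)-\mathsf A(\lambda)\big(q-\mathsf q(\lambda)\big).
\]

Throughout, $\Lambda$ denotes a compact set of parameters $\lambda$. Put $e_+=e+2K+1\geq1+|\xi_0|^2/K$. Uniformly in $\Phi\in\cP$ and $\lambda\in\Lambda$, we have $|q|+|j|\leq Ce_+$ and $\lambda\cdot q\geq ce_+-C$, and the density of $\nu_\lambda$ is bounded below on the unit ball. Hence $\mathcal Z^{\pm1}$, $\mathsf q$, $\mathsf C^{\pm1}$ and $\mathsf A$ are uniformly bounded. There is therefore $\theta_0=\theta_0(\Lambda)>0$ such that, with the same uniformity,
\begin{equation}\label{unif}
\lambda\cdot q-2\theta_0|\hj_\lambda|\geq ce_+-C .
\end{equation}
By dominated convergence, the thermodynamic quantities converge whenever $\lambda$ converges and $U,V,V'$ converge locally in Lebesgue measure within $\cP$.

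We write $\mathrm H(f|\nu)$ for relative entropy. We use its convexity, its joint lower semicontinuity, its superadditivity when $\nu$ is a product, and the entropy inequality $f(a)\leq\mathrm H(f|\nu)+\log\nu(\re^a)$; see \cite{KL}. For a shift-invariant probability measure $\mu$ on the infinite chain, with marginal $\mu_n$ on $n$ consecutive cells, the specific relative entropy is
\[
h(\mu|\nu)=\lim_n n^{-1}\mathrm H(\mu_n|\nu)=\sup_n n^{-1}\mathrm H(\mu_n|\nu).
\]
It is the average of its values on the ergodic components of $\mu$ \cite[Thm 15.20]{Georgii}.

\section{Main results}\label{secresults}

There is a residual, hence dense, set $\mathcal R\subset\cP$ for which both theorems below hold. It is defined in Section \ref{secproofs}.

\subsection{The Euler equations}

Let $\mathbb T=\R/\Z$. The Euler equations for a profile $\lambda(t,y)$, $y\in\mathbb T$, are $\p_t\mathsf q(\lambda)+\p_y\mathsf j(\lambda)=0$. With $\mathsf q=(\mathsf l,3v,\mathsf e)$, they are the equations of compressible gas dynamics in Lagrangian coordinates,
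\begin{equation}\label{euler}
\p_t\mathsf l=\p_yv,\qquad 3\,\p_tv=-\p_yP,\qquad \p_t\mathsf e=-\p_y(Pv).
\end{equation}
The local Gibbs state $\nu^N_t$ on the ring is the product measure with parameter $\lambda(t,x/N)$ in cell $x$.

\begin{theorem}[Euler equations]\label{thmeuler}
Let $\Phi\in\mathcal R$, and let $\lambda\in C^2([0,t_0]\times\mathbb T)$ be any solution of \eqref{euler} with $\beta>0$. Let $f^N_t$ be the law at time $Nt$ of the solution of Newton's equations \eqref{newton} on the ring of $N$ cells. If $\mathrm H(f^N_0|\nu^N_0)=o(N)$, then
\[
\mathrm H(f^N_t|\nu^N_t)=o(N)\qquad\text{for every }t\in[0,t_0].
\]
In particular, for every continuous $\varphi$, in probability,
\[
\lim_{N\to\infty}\frac1N\sum_x\varphi(x/N)\,q_x(Nt)=\int_{\mathbb T}\dd y\,\varphi(y)\,\mathsf q(\lambda(t,y)).
\]
\end{theorem}

The only randomness is in the initial condition. The same $\Phi$ serves for all $N$ and all smooth solutions, of any amplitude. No subsequence or time average is taken.

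\subsection{The space of ballistic waves}

Fix $\lambda$. As in \cite{Spohn,Doyon}, the space $\mathcal H_0$ of extensive observables is the completion of the local functions in $L^2(\nu_\lambda)$, modulo null vectors, under
\[
\langle a,a'\rangle_0=\sum_{x\in\Z}\Cov_{\nu_\lambda}(\iota_xa,a').
\]
If $a$ depends on $n$ consecutive cells, then
\begin{equation}\label{normbound}
\|a\|_0^2\leq2n\Var a .
\end{equation}
Let $\cD$ be the span of the functions that are smooth and compactly supported in the variables of some finite interval of cells. It is dense in $\mathcal H_0$. The space of conserved charges is
\[
\mathcal Q_0=(L\cD)^\perp\subset\mathcal H_0 .
\]
This is the most inclusive definition: it contains the invariant vectors of any unitary time evolution whose generator extends $L$, compare \cite[Sect.~5.4]{Doyon}. Differentiating $\nu_\lambda(Lg)=0$ in $\lambda$ shows that it contains the three components of $q$. For local $a$, let $\mathbb Pa$ be the linear combination of the components of $q-\mathsf q$ given by orthogonal projection in $\mathcal H_0$.

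For a fixed integer $m$, and the ring started in $\nu_\lambda$, define the fluctuation field
\[
\mathcal F_t(a)=N^{-1/2}\sum_x\re^{2\pi\ri mx/N}\big((\iota_xa)(\xi(Nt))-\nu_\lambda(a)\big).
\]

\begin{theorem}[Finite-dimensionality and linearised Euler equations]\label{thmcharges}
Let $\Phi\in\mathcal R$. For every $\lambda$:
\begin{itemize}
\item[I.] $\mathcal Q_0$ is three-dimensional, spanned by length, momentum and energy.
\item[II.] For every local $a\in L^2(\nu_\lambda)$ and every $m,t$, in $L^2(\nu_\lambda)$ as $N\to\infty$,
\[
\int_0^t\dd s\,\mathcal F_s(a-\mathbb Pa)\to0,\qquad \mathcal F_t(q)-\re^{2\pi\ri mt\mathsf A}\mathcal F_0(q)\to0 .
\]
\end{itemize}
\end{theorem}

Point I excludes additional local, quasi-local and pseudolocal charges alike. Point II is the Boltzmann-Gibbs principle, together with the linearised Euler equations for a $3\times3$ flux Jacobian. Some restriction on $\Phi$ is necessary, since $\cP$ contains the harmonic chain.

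\section{Stationary states and a criterion for hydrodynamics}\label{seccrit}

\subsection{Two defects of ergodicity}

A shift-invariant probability measure $\mu$ is called \emph{stationary} if $h(\mu|\nu_\lambda)<\infty$ and $\mu(Lg)=0$ for all $g\in\cD$. The first condition does not depend on $\lambda$, and implies $\mu(e_+)<\infty$. For $\alpha\in\R^3$ put
\[
\Psi(\mu)=\alpha\cdot\mu(\hj_\lambda)-h(\mu|\nu_\lambda).
\]
For $0<\theta\leq\theta_0$ and $a\in\cD$, define
\begin{align*}
\Pi(\Phi;\Lambda,\theta)&=\sup\{\Psi(\mu):\ \mu\text{ stationary},\ \lambda\in\Lambda,\ |\alpha|\leq\theta\}\ \geq0,\\
\Delta(\Phi;\Lambda,a)&=\sup_{\lambda\in\Lambda}\ \mathrm{dist}_{\mathcal H_0}\big(a,\ L\cD+\spa q\big).
\end{align*}
Thus $\Pi$ is small when a stationary state must pay, in entropy, for any current that differs from the linearised equilibrium value.

\begin{lemma}\label{lemcompact}
Let $\Phi_k\to\Phi$ in $\cP$, locally in $C^1$. Let $\lambda_k\to\lambda$ in $\Lambda$ and $\alpha_k\to\alpha$, with $|\alpha_k|\leq\theta_0$. Let $f_k$ be probability measures on $n_k\to\infty$ consecutive cells, such that
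\[
\Psi_k=n_k^{-1}\Big(\sum_x\alpha_k\cdot f_k(\iota_x\hj_{\lambda_k})-\mathrm H(f_k|\nu_{\lambda_k})\Big),
\]
computed with $\Phi_k$, is bounded below. Along a subsequence, the shift averages $\tilde f_k$ converge weakly to a shift-invariant $\mu$ with $h(\mu|\nu_\lambda)<\infty$, and
\[
\limsup\Psi_k\leq\Psi(\mu),\qquad \tilde f_k(L_kg)\to\mu(Lg)\quad(g\in\cD).
\]
\end{lemma}
\begin{proof}
Let $\tilde\nu_k$ be the product measure with one-cell law proportional to $\re^{\alpha_k\cdot\hj_{\lambda_k}}\nu_{\lambda_k}$. Then
\[
\Psi_k=\log\nu_{\lambda_k}(\re^{\alpha_k\cdot\hj_{\lambda_k}})-n_k^{-1}\mathrm H(f_k|\tilde\nu_k),
\]
and the analogous identity holds for $\Psi(\mu)$. By \eqref{unif}, the one-cell laws of $\tilde\nu_k$ converge and $\tilde\nu_k(\re^{ce_+/2})$ is bounded. The entropy inequality then bounds $\tilde f_k(e_+)$, which gives tightness. By superadditivity and convexity, the $m$-cell marginal of $\tilde f_k$ has entropy at most $(m+o(1))n_k^{-1}\mathrm H(f_k|\tilde\nu_k)$ relative to $\tilde\nu_k$. Lower semicontinuity gives the first claim. The functions $L_kg$ converge locally uniformly and grow at most linearly, uniformly in $k$, so the bound on second moments gives the second claim.
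\end{proof}

\begin{lemma}\label{lemusc}
$\Pi$ and $\Delta$ are upper semicontinuous in $\Phi\in\cP$.
\end{lemma}
\begin{proof}
For $\Pi$, apply Lemma \ref{lemcompact} to marginals of near-maximisers. For fixed $g\in\cD$ and $c\in\R^3$, the norm $\|a-c\cdot q-Lg\|_0$ is continuous in $(\Phi,\lambda)$. Its infimum over $g,c$ is upper semicontinuous, and this survives the supremum over the compact set $\Lambda$.
\end{proof}

\subsection{Relative entropy}

\begin{lemma}\label{lemyau}
Take any $\Phi\in\cP$ in the setting of Theorem \ref{thmeuler}. Suppose that the profile has values in $\Lambda$, and that $|\p_y\lambda|\leq M$ with $M>0$. For $0<\theta\leq\theta_0$,
\[
\limsup_{N\to\infty}N^{-1}\mathrm H(f^N_t|\nu^N_t)\leq\Pi(\Phi;\Lambda,\theta)\,\re^{Mt/\theta}.
\]
\end{lemma}
\begin{proof}
Write $h_N(t)=N^{-1}\mathrm H(f^N_t|\nu^N_t)$ and $\lambda_x=\lambda(t,x/N)$. The mean of $\sum_x\iota_xe_+$ is conserved, and is $O(N)$ by the entropy inequality. By Liouville's theorem,
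\begin{equation}\label{liouville}
h_N(t)=\mathrm{const}+N^{-1}\sum_x\big(\lambda_x\cdot f^N_t(q_x)+\log\mathcal Z(\lambda_x)\big).
\end{equation}
In particular $h_N$ is uniformly bounded. By \eqref{cont} and summation by parts,
\[
h_N(t)-h_N(0)=\int_0^t\frac{\dd s}N\sum_xf^N_s\big(\p_t\lambda_x\cdot(q_x-\mathsf q(\lambda_x))+\p_y\lambda_x\cdot j_x\big)+O(N^{-1}).
\]
Since $\mathsf B$ and $\mathsf C$ are symmetric, \eqref{euler} reads $\p_t\lambda=-\mathsf A^{\mathrm T}\p_y\lambda$. Since $\mathsf j$ is a gradient, $\int\dd y\,\p_y\lambda\cdot\mathsf j(\lambda)=0$. With $\alpha_x=\theta\,\p_y\lambda_x/M$, we obtain
\begin{equation}\label{yau}
\frac\theta Mh_N(t)-\int_0^t\dd s\,h_N(s)=\int_0^t\frac{\dd s}N\Big(\sum_x\alpha_x\cdot f^N_s(\iota_x\hj_{\lambda_x})-\mathrm H(f^N_s|\nu^N_s)\Big)+o(1).
\end{equation}

Divide $[0,t]\times\mathbb T$ into rectangles of mesh $\delta$, and freeze $\lambda$ and $\alpha$ on each. By \eqref{liouville} and the energy bound, the right-hand side changes by $O(\delta)$. By superadditivity and convexity, it is then at most the sum over rectangles of their area times an expression $\Psi_k$ as in Lemma \ref{lemcompact}, in which $f_k$ is the time-averaged marginal on the rectangle. Every limit point is stationary, because the time average of $f^N_s(\iota_xLg)$ is $O(N^{-1})$. So the upper limit of \eqref{yau} is at most $t\,\Pi$. By Fatou's lemma, $\bar h=\limsup h_N$ satisfies $\bar h(t)\leq(M/\theta)\int_0^t(\bar h+\Pi)$, and Gronwall's inequality concludes.
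\end{proof}

A very small $\theta$ is thus harmless, provided that $\Pi$ can be made much smaller still.

\subsection{Bounds from a finite time}

On the ring of $N$ cells, let $\overline a=T^{-1}\int_0^T\dd t\sum_x(\iota_xa)(\xi(t))$. Starting from $\nu_\lambda$, define
\begin{equation}\label{finite}
\pi_{N,T}(\Phi;\lambda,\alpha)=\frac1N\log\E\exp\big(\alpha\cdot\overline{\hj_\lambda}\big),\qquad
\mathsf D_{N,T}(\Phi;\lambda,a)=\frac1N\Var\big(\overline{a-\mathbb Pa}\big).
\end{equation}
As $\sum_xq_x$ is conserved, for large $N$ we also have
\begin{equation}\label{drude}
\mathsf D_{N,T}=\min_{c\in\R^3}N^{-1}\Var\big(\overline{a-c\cdot q}\big)=N^{-1}\Var\overline a-\|\mathbb Pa\|_0^2 .
\end{equation}

\begin{lemma}\label{lemfinite}
Suppose that $U,V$ have bounded second derivatives. For every $T>0$,
\[
\Pi(\Phi;\Lambda,\theta)\leq\sup_{\lambda\in\Lambda,\,|\alpha|\leq\theta}\liminf_{N\to\infty}\pi_{N,T},\qquad
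\Delta(\Phi;\Lambda,a)^2\leq2\sup_{\lambda\in\Lambda}\liminf_{N\to\infty}\mathsf D_{N,T}.
\]
\end{lemma}
\begin{proof}
Close the cells $1,\dots,N$ of the infinite chain into a ring, with flow $\phi_t$ and generator $L_N$. On functions of these cells, $L_N-L$ is a vector field with only two nonzero components, which grow linearly in the cells $0,1,N,N+1$. For $t\leq T$, the linearised flow and its transpose are bounded on $\ell^2$ and $\ell^4$, uniformly in $N$.

Let $a'$ be $\alpha\cdot\hj_\lambda$ or $a-\mathbb Pa$, and $G_t=\sum_x(\iota_xa')\circ\phi_t$ on the ring, so that $\p_tG_t=L_NG_t$. The gradient of $G_t$ grows at most linearly. By truncation, smooth local functions with this property may replace $g\in\cD$ in the relations $\mu(Lg)=0$ and $\langle\psi,Lg\rangle_0=0$.

Take $a'=\alpha\cdot\hj_\lambda$, and let $\mu$ be stationary. Since $|\nabla G_t|\leq C_T(\sqrt N+|\xi|)$, we have $\p_t\mu(G_t)=\mu((L_N-L)G_t)=O(\sqrt N)$. Averaging over $t$ and using the entropy inequality,
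\[
N\alpha\cdot\mu(\hj_\lambda)\leq Nh(\mu|\nu_\lambda)+N\pi_{N,T}+O(\sqrt N).
\]

Now take $a'=a-\mathbb Pa$, and a unit vector $\psi$ orthogonal to $L\cD$ and $q$. By the $\ell^4$ bound and the shift symmetry of the ring, each partial derivative of $G_t$ is bounded in $L^4(\nu_\lambda)$, uniformly in $N$. So $(L_N-L)G_t$ is bounded in $L^2(\nu_\lambda)$, and \eqref{normbound} gives $\p_t\langle\psi,G_t\rangle_0=O(\sqrt N)$. Also $\langle\psi,G_0\rangle_0=N\langle\psi,a\rangle_0+O(\sqrt N)$. Averaging over $t$ and using \eqref{normbound} again,
\[
N|\langle\psi,a\rangle_0|\leq N\sqrt{2\mathsf D_{N,T}}+O(\sqrt N).\qedhere
\]
\end{proof}

\section{Ergodicity from rare collisions}\label{secnoise}

We now study an auxiliary stochastic dynamics. It will be imitated by a Hamiltonian one in Section \ref{secdet}.

\subsection{Regular potentials and the collision process}

\begin{defi}\label{defreg}
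$\Phi\in\cP$ is regular if the inequalities \eqref{class} are strict, $U$ and $V$ have bounded second derivatives, and the functions $V''$ and $U_{11}U_{112}-U_{12}U_{111}$ are nonzero almost everywhere. Subscripts denote partial derivatives.
\end{defi}

\begin{lemma}\label{lemdense}
Regular potentials are dense in $\cP$.
\end{lemma}
\begin{proof}
The pair $U_0=|\rho|^2/2+\sin\rho_1\sin\rho_2$, $V_0=r^2/2$ is regular. Given $\Phi$, take a smooth cutoff $\chi$ equal to $1$ on a large ball. Replace $U$ by $\chi U+(1-\chi)U_0$, and $V'$ by $\chi V'+(1-\chi)K(r+\mathrm{sgn}\,r)$, keeping $V(0)$. The result is in $\cP$ and has bounded second derivatives. Mix it with $(U_0,V_0)$, with weight $\sigma\in(0,1)$ on the latter. At almost every point, the two functions in Definition \ref{defreg} are nonzero polynomials in $\sigma$. By Fubini's theorem the mixture is regular for almost every $\sigma$.
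\end{proof}

Project the three positions and the three momenta of molecule $x$ onto the plane orthogonal to $(1,1,1)$, and let $w_x,u_x\in\R^2$ be orthonormal coordinates of the projections. Then $w_x$ is an invertible linear function of $\rho_x$, and $\dot w_x=u_x$. Adding a function $W(w)$ to $U$ adds $-\nabla W(w_x)$ to $\dot u_x$, and changes no other equation.

Fix an open disc $D\subset\R^2$, and a smooth $\gamma\geq0$ with $\{\gamma>0\}=D$. Let $R_x^\vartheta$ rotate $u_x$ by the angle $\vartheta$, leaving the total momentum of the molecule and all other variables unchanged. The \emph{collision process} on a ring has generator $L+S$, where
\begin{equation}\label{S}
Sg=\sum_x\gamma(w_x)|u_x|\int_0^{2\pi}\frac{\dd\vartheta}4\sin\frac\vartheta2\ \big(g\circ R_x^\vartheta-g\big).
\end{equation}
It conserves $\sum_xq_x$ and leaves each $\nu_\lambda$ invariant. Its time reversal has generator $-L+S$. We denote by $\pi^*_{N,T}$ and $\mathsf D^*_{N,T}$ the quantities \eqref{finite} for this process; \eqref{drude} still holds.

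\subsection{Propagation along the chain}

By a \emph{momentum rotation} of an interval of cells, we mean a special orthogonal transformation of their momenta that fixes the vector $(1,\dots,1)$.

\begin{lemma}\label{lemprop}
Let $\Phi$ be regular. Let $f_I$, for finite intervals of cells $I$, be a consistent family of integrable densities, possibly signed, with finite first moments. Suppose that it gives zero integral to $Lg$ and to $Sg$ for all $g\in\cD$. Then, for $I\supset[x,x+n]$, the function $1_{\{w_x\in D\}}f_I$ is invariant under the momentum rotations of $[x+1,x+n]$.
\end{lemma}
\begin{proof}
We take $x=0$; by consistency we may take $I$ large.

\emph{The first symmetry.} Let $\varphi_z$ be the polar angle of $u_z$. On functions that depend on these angles through a factor $\exp(\ri\sum_zm_z\varphi_z)$, the operator $S$ acts as multiplication by $-\sum_z\gamma(w_z)|u_z|c_{m_z}$, where $c_0=0$ and $c_m>0$ for $m\neq0$. So the Fourier coefficients of $f_I$ with $m_0\neq0$ vanish on $\{w_0\in D\}$. There, $f_I$ is annihilated by $Y=Ju_0\cdot\p_{u_0}$, where $J$ is the rotation by $\pi/2$.

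\emph{Brackets.} Let $O$ be the open set where $w_0\in D$, $u_0\neq0$, and the two functions of Definition \ref{defreg} are nonzero in the cells $0,\dots,n$. It has full measure in $\{w_0\in D\}$. Let $\cG$ be the set of smooth vector fields $X$ on $O$, involving finitely many variables, such that $XH=0$, and $Xf_I=0$ as a distribution for all large $I$. It contains $Y$, and is stable under brackets and under multiplication by smooth local functions.

It is also stable under $X\mapsto[X,L]$. Indeed, the hypothesis on $Lg$ reads
\[
L_If_I+\p'k'+\p''k''=0 .
\]
Here $L_I$ collects the terms of $L$ that involve only cells of $I$; $\p',\p''$ are derivatives in two variables of the end cells; and $k',k''$ are integrals of a larger marginal against functions of the variables outside $I$. For large $I$, the field $X$ commutes with $\p',\p''$ and annihilates $k',k''$. Hence $[X,L]f_I=[X,L_I]f_I=0$.

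Let $\cE=u_0\cdot\p_{u_0}$, so that $\cE H=|u_0|^2\neq0$. Let $\cM$ be the set of sums of an element of $\cG$ and a smooth local multiple of $\cE$. It has two properties.
\begin{itemize}
\item[(a)] If $X\in\cM$ and $XH=0$, then $X\in\cG$.
\item[(b)] If $X,X'\in\cM$ both commute with $\cE$, then $[X,X']\in\cM$. Indeed, it differs from the bracket of their components in $\cG$ by a multiple of $\cE$.
\end{itemize}
Both components of $\p_{u_0}$ are combinations of $Y$ and $\cE$, so they lie in $\cM$. The components of $B=[\p_{u_0},L]$ are constant fields in the variables $s_i$. Modulo combinations of $\p_{u_0}$,
\[
[Y,L]\equiv Ju_0\cdot B,\qquad[Y,[Y,L]]\equiv-u_0\cdot B,\qquad[\cE,L]\equiv u_0\cdot B .
\]
Therefore $[\cE,L]\in\cM$, and $\cM$ is stable under $X\mapsto[X,L]$.

\emph{Induction.} Define
\[
\mathsf d_i=\p_{p_{i+1}}-\p_{p_i},\qquad \mathsf b_i=2\p_{s_i}-\p_{s_{i-1}}-\p_{s_{i+1}},\qquad \mathsf g_i=\sum_k\cU_{ik}\,\mathsf d_k .
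\]
Since $L=\sum_i\big((p_{i+1}-p_i)\p_{s_i}-\cU_i\mathsf d_i\big)$, we have
\begin{equation}\label{brackets}
[\mathsf d_i,L]=\mathsf b_i,\qquad[\mathsf b_i,L]=\mathsf g_{i+1}-2\mathsf g_i+\mathsf g_{i-1}.
\end{equation}
We know that $\mathsf d_1,\mathsf d_2\in\cM$. Suppose $\mathsf d_i\in\cM$ for $1\leq i\leq3z+2$, with $z<n$. The Hessian of $\cU$ is block diagonal, so $\mathsf g_i\in\cM$ for the same $i$. By \eqref{brackets}, $\cM$ contains $\mathsf g_{3z+3}=V''(r_z)\mathsf d_{3z+3}$. It thus contains $\mathsf d_{3z+3}$, then $\mathsf b_{3z+3}$, and then both
\[
\mathsf g_{3z+4}=U_{11}\mathsf d_{3z+4}+U_{12}\mathsf d_{3z+5},\qquad
[\mathsf g_{3z+4},\mathsf b_{3z+3}]=U_{111}\mathsf d_{3z+4}+U_{112}\mathsf d_{3z+5},
\]
the second by (b). The coefficients are evaluated at $\rho_{z+1}$, and their determinant is nonzero on $O$. So $\mathsf d_{3z+4},\mathsf d_{3z+5}\in\cM$.

The generators of the momentum rotations of $[1,n]$ are combinations of $\mathsf d_4,\dots,\mathsf d_{3n+2}$ and annihilate $H$. By (a) they lie in $\cG$. Their flows preserve $O$, which proves the lemma.
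\end{proof}

\subsection{Stationary states and conserved charges}

\begin{lemma}\label{lemclass}
Let $\Phi$ be regular.
\begin{itemize}
\item[I.] If $\mu$ is stationary and $\mu(Sg)=0$ for all $g\in\cD$, then $\mu$ is a mixture of Gibbs states and of a shift-invariant measure under which $w_0\notin D$ almost surely.
\item[II.] For every $\lambda$, the space $L\cD+S\cD+\spa q$ is dense in $\mathcal H_0$.
\end{itemize}
\end{lemma}
\begin{proof}
I. Let $\gamma_n$, $m_n$ and $k_n$ be the averages of $\gamma(w_x)$, $p_i$ and $p_i^2$ over the cells in $[-n,n]$. By the ergodic theorem they converge, to limits that we write as $\bar\gamma$, $v$ and $v^2+\beta^{-1}$. On $\{\bar\gamma=0\}$ we have $w_0\notin D$ almost surely. It remains to consider the event $\Omega=\{\bar\gamma>0\}$.

On $\Omega$, every interval has a cell to its left with $w_x\in D$. Decomposing according to the nearest such cell, Lemma \ref{lemprop} shows that $1_\Omega\mu$ is invariant under all momentum rotations. Given all the $s_i$, the values $m_n,k_n$, and the momenta outside $[-n,n]$, the momenta inside are therefore uniform on a sphere. Let $n\to\infty$. On $\Omega$, conditionally on $(s_i)$, $v$ and $\beta$, the momenta are independent Gaussians of mean $v$ and variance $\beta^{-1}$. This variance is positive, since the marginals of $\mu$ have densities.

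Next we check that conditioning on $(\bar\gamma,v,\beta)$ preserves stationarity on $\Omega$. The functions $L\gamma_n$, $Lm_n$ and $Lk_n$ converge in $L^1(\mu)$ by the ergodic theorem. Their limits vanish on $\Omega$. Indeed, up to telescopic sums of the forces $\cU_i-\cU_{i-1}$, they are averages of $u_x\cdot\nabla\gamma(w_x)$ and of $(p_i-v)(\cU_i-\cU_{i-1})$, which are conditionally independent and centred. As in Lemma \ref{lemfinite}, we may use the test function $g\,\phi(\gamma_n,m_n,k_n)$, with $g\in\cD$ and $\phi\in C_c^\infty((0,\infty)\times\R^2)$. In the limit, $\mu\big(\phi(\bar\gamma,v,v^2+\beta^{-1})Lg\big)=0$.

Under the conditional law, take $g=(p_i-v)\chi(s)$, with $\chi$ a smooth, compactly supported function of finitely many $s_k$. Averaging over the momenta shows that
\[
\E\big[\beta^{-1}\p_{s_i}\chi-\cU_i\chi\big]\quad\text{does not depend on }i .
\]
Averaging $i$ over distant links, its value is $\E[P\chi]$, where $-P$ is the ergodic average of $V'(r_x)$. We may multiply $\chi$ by smooth bounded functions of averages of $V'$ over distant links. Hence, conditionally on $P$ as well,
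\[
\E\big[\beta^{-1}\p_{s_i}\chi-(\cU_i+P)\chi\big]=0\quad\text{for all }i .
\]
So the $s_i$ have the Gibbs law with parameters $\beta,P$.

II. Let $\psi$ be orthogonal to $L\cD$ and $S\cD$. By \eqref{normbound}, there is a centred function $\psi_I$ of the cells in $I$ such that $\langle\psi,a\rangle_0=\nu_\lambda(\psi_Ia)$ for all $a$ depending on these cells, and
\begin{equation}\label{linear}
\nu_\lambda(\psi_I^2)\leq2|I|\,\|\psi\|_0^2 .
\end{equation}
Lemma \ref{lemprop} applies to the family $\psi_I\nu_\lambda$. Let $R$ be a momentum rotation of an interval, and $E_n$ the event that none of the $n$ cells to its left has $w_x\in D$. For $a\in\cD$,
\[
\langle\psi,a-a\circ R\rangle_0=\langle\psi,(a-a\circ R)1_{E_n}\rangle_0=O(\sqrt n\,\re^{-cn}).
\]
So $\psi_I$ is invariant under momentum rotations, and in particular under even permutations of the momenta.

Expand $\psi_I$ into its orthogonal Hoeffding components, taking as independent variables the individual momenta and the triples $(\rho_x,r_x)$. The components do not depend on $I$, and are covariant under shifts. Consider a component that involves a momentum and at least one other variable. Shifts and permutations produce at least $c|I|^2$ orthogonal copies of it in $\psi_I$, so it vanishes by \eqref{linear}. The dependence on momenta is therefore of the form $\sum_i\phi(p_i)$. Rotations preserve the degree in the Hermite expansion, and $\sum_i(p_i-v)^k$ is not invariant for $k\geq3$. Hence $\phi$ is quadratic.

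The components of $q$ are orthogonal to $L\cD$ and $S\cD$. After subtracting multiples of momentum and energy, $\psi_I$ depends only on the $s_i$. Testing with $g=(p_i-v)\chi(s)$ now gives $(\p_{s_i}-\p_{s_{i-1}})\psi_I=0$, so $\psi_I$ is a function of the total length of $I$. In particular it is symmetric in the cells, and the same counting removes all components that involve two or more cells. Thus $\psi_I$ is both a function of the total length and a sum of functions of the lengths of the cells. It is therefore affine in the total length.
\end{proof}

\subsection{Long-time estimates}

\begin{lemma}\label{lemnoise}
Let $\Phi$ be regular. There is $\theta_1\in(0,\theta_0]$, depending only on $\Phi$, $\Lambda$ and $D$, with the following property. If $N_k,T_k\to\infty$, and $\Phi_k\in\cP$ converge to $\Phi$ locally in $C^1$, then
\[
\sup_{\lambda\in\Lambda,\,|\alpha|\leq\theta_1}\pi^*_{N_k,T_k}(\Phi_k;\lambda,\alpha)\to0,\qquad
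\sup_{\lambda\in\Lambda}\mathsf D^*_{N_k,T_k}(\Phi_k;\lambda,a)\to0\quad(a\in\cD).
\]
\end{lemma}
\begin{proof}
\emph{Choice of $\theta_1$.} We want $\Psi(\mu)\leq0$ for every $\mu$ as in Lemma \ref{lemclass}.I. It suffices to treat the two kinds of components. For any shift-invariant $\mu$, the entropy inequality and \eqref{unif} give $\theta_0\,\mu(|\hj_\lambda|)\leq h(\mu|\nu_\lambda)+C$. So, on any family of states whose entropy $h$ is bounded away from zero, $\Psi\leq0$ for small $|\alpha|$. This covers the states with $w_0\notin D$, for which $h\geq-\log(1-\nu_\lambda(w_0\in D))$. It also covers $\nu_{\lambda'}$ with $|\lambda'-\lambda|\geq\delta$, because $h(\nu_{\lambda'}|\nu_\lambda)$ increases along rays from $\lambda$. For $|\lambda'-\lambda|\leq\delta$ and $\delta$ small, the definition of $\hj_\lambda$ gives
\[
|\nu_{\lambda'}(\hj_\lambda)|\leq C|\lambda'-\lambda|^2\leq C'h(\nu_{\lambda'}|\nu_\lambda).
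\]
Hence a suitable $\theta_1$ exists.

\emph{The first limit.} By compactness we may work along a sequence $(\lambda_k,\alpha_k)\to(\lambda,\alpha)$; we drop the index $k$. Let $\mathbf P$ be the law of the stationary collision process on $[0,T]$, let $F=\alpha\cdot\overline{\hj_\lambda}$, and let $\mathbf Q\propto\re^F\mathbf P$. Then
\[
0\leq N\pi^*_{N,T}=\mathbf Q(F)-\mathrm H(\mathbf Q|\mathbf P).
\]
By the entropy inequality, Jensen's inequality and \eqref{unif}, $2\mathbf Q(F)\leq\mathrm H(\mathbf Q|\mathbf P)+CN$. So $\mathrm H(\mathbf Q|\mathbf P)\leq CN$. The time-averaged one-time marginal $f$ of $\mathbf Q$ is shift-invariant, and
\[
\pi^*_{N,T}\leq\alpha\cdot f(\hj_\lambda)-N^{-1}\mathrm H(f|\nu_\lambda).
\]
By Lemma \ref{lemcompact} and the choice of $\theta_1$, it remains to prove $f(Lg)\to0$ and $f(Sg)\to0$ for $g\in\cD$.

Let $G=\sum_x\iota_xg$ and $|\delta|\leq1$. The exponential martingale
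\[
M=\exp\Big(\delta G(T)-\delta G(0)-\int_0^T\dd t\,\re^{-\delta G}(L+S)\re^{\delta G}\Big)
\]
has $\mathbf P(M)\leq1$, so $\mathbf Q(\log M)\leq CN$. A collision at $x$ changes $G$ by $O(1)$, and only if $|u_x|\leq C$. Therefore $\re^{-\delta G}(L+S)\re^{\delta G}=\delta(L+S)G+O(\delta^2N)$. The choices $\delta=\pm T^{-1/2}$ give $f((L+S)g)=O(T^{-1/2})$. The same argument for the reversed process gives $f((-L+S)g)=O(T^{-1/2})$.

\emph{The second limit.} Let $\lambda_k\to\lambda$ and $\ep>0$. By Lemma \ref{lemclass}.II, there are $c\in\R^3$ and $g_\pm\in\cD$ such that
\[
a'=a-c\cdot q-(L+S)g_+-(-L+S)g_-
\]
has $\|a'\|_0<\ep$ at $(\Phi,\lambda)$. The same holds at $(\Phi_k,\lambda_k)$ for large $k$, and then $N^{-1}\Var\overline{a'}\leq\ep^2$. The time integrals of $\sum_x\iota_x(\pm L+S)g_\pm$ are boundary terms of variance $O(N)$, plus forward or backward martingales of variance $O(NT)$. By \eqref{drude}, $\limsup\mathsf D^*_{N,T}\leq\ep^2$.
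\end{proof}

\section{Collisions from a smooth potential}\label{secdet}

In this section $N$ and $T$ are fixed. The shapes $w_x(t)$ trace $N$ curves in one plane. We place small scatterers in this plane, the same for all molecules. They act like the collision process provided that no scatterer is met twice.

\subsection{Absence of exact returns}

\begin{defi}
$\Phi$ has no returns if the following holds almost surely for the collision process, started from an absolutely continuous law. Whenever molecule $z$ collides at a time $t_0\in[0,T]$, we have $w_x(t)\neq w_z(t_0)$ for all $x$ and $t\in[0,T]$ with $(x,t)\neq(z,t_0)$.
\end{defi}

\begin{lemma}\label{lemreturn}
Given $(U,V)\in\cP$, there are smooth functions $W$ supported in $\overline D$, arbitrarily small in $C^2$, such that $(U+W,V)$ has no returns.
\end{lemma}
\begin{proof}
Choose $W_k\in C_c^\infty(D)$ whose span is $C^1$-dense in $C_c^\infty(D)$. Normalise them so that $W=\sum_k\sigma_kW_k$ converges in $C^\infty$, and is as small as required, for all $\sigma\in[-1,1]^{\mathbb N}$. We show that almost every $\sigma$ works.

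A \emph{history} consists of an initial point $\xi$ and finitely many collisions $(z_i,t_i,\vartheta_i)$, specifying molecule, time and angle. Given the labels $z_i$, the law of the history is absolutely continuous. At fixed times and angles, the evolution preserves Lebesgue measure. So we may restart the clock just after any collision. By time reversal, it suffices to exclude returns at later times. We discard the null set of histories in which some $u_x$ vanishes, or two of the $w_x$ coincide, at some time; these are conditions of codimension two.

Thus let $w^*=w_z(0)\in D$, and suppose that $t_*>0$ is the first time at which some $w_x(t_*)$ equals $w^*$. Keep only the collisions strictly before $t_*$. Let $\mathbf e$ be the direction of $u_x(t_*)$, and $\mathbf n=J\mathbf e$. For nearby histories and potentials, let $\tau$ be the time near $t_*$ at which $(w_x(\tau)-w_z(0))\cdot\mathbf e=0$, and set
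\[
F=(w_x(\tau)-w_z(0))\cdot\mathbf n .
\]
A return near $t_*$ requires $F=0$. The set of triples $(\sigma,\text{history},t_*)$ is covered by countably many such neighbourhoods, so we may argue locally.

\emph{Case 1: $u_z(0)$ is not a negative multiple of $\mathbf e$.} During $[0,t_*]$, only two arcs come close to $w^*$: the outgoing arc of $w_z$ and the incoming arc of $w_x$. They lie in different directions from $w^*$. So there is a small ball in $D$, arbitrarily close to $w^*$, that meets only a short piece of the incoming arc. The first variation of $F$ under a potential $W'$ supported in this ball is
\[
-\int\dd t\,\zeta(t)\cdot\nabla W'(w_x(t)),\qquad\zeta(t)=(t_*-t)\,\mathbf n+O\big((t_*-t)^2\big),
\]
where $\zeta(t)$ is the response of $F$ to a change of $u_x(t)$. Choose $W'$ to vanish on the arc, with a normal derivative that is non-negative and not identically zero. The variation is then nonzero. By density, $\p F/\p\sigma_k\neq0$ for some $k$. Locally, $\{F=0\}$ meets each line in the direction $\sigma_k$ at most once, so it is null in $(\sigma,\text{history})$.

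\emph{Case 2: $u_z(0)=-\kappa\,u_x(t_*)$ with $\kappa>0$.} We show that for every $\sigma$ such histories form a null set. Otherwise, take a Lebesgue density point of this set as the base point. Both $F$ and $G=u_x(\tau)\wedge u_z(0)$ vanish on the set, so $\dd F=\dd G=0$ at the base point, as functions of $\xi$ and of all $t_i,\vartheta_i$.

Each collision of the base history is the specular reflection of $w_{z_i}$ on a straight mirror, normal to the change in $u_{z_i}$. Fix these mirrors, each acting only on the corresponding passage. Then $t_i$ and $\vartheta_i$ become smooth functions of $\xi$, and the evolution is a Hamiltonian billiard flow in the particle positions and momenta, at fixed total length. On an energy level, its Poincar\'e map from the section $\{(w_z-w^*)\cdot\mathbf e=0\}$ to the section $\{(w_x-w^*)\cdot\mathbf e=0\}$ is symplectic.

The functions $(Q_0,P_0)=(w_z\cdot\mathbf n,u_z\cdot\mathbf n)$ form a canonical pair on the first section, and $(Q_1,P_1)=(w_x\cdot\mathbf n,u_x\cdot\mathbf n)$ on the second. At the base point, $\dd F=\dd G=0$ gives $\dd Q_1=\dd Q_0$ and $\dd P_1=-\kappa^{-1}\dd P_0$. So $\{Q_1,P_1\}=-\kappa^{-1}\neq1$, a contradiction.

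Fubini's theorem concludes the proof.
\end{proof}

\subsection{The Boltzmann-Grad limit}

\begin{lemma}\label{lemgrad}
Let $\Phi=(U,V)\in\cP$ have no returns. There is a sequence of smooth $W_\eta\geq0$, $\eta\to0$, supported within distance $\eta$ of $D$, such that $\Phi_\eta=(U+W_\eta,V)$ satisfies
\[
\pi_{N,T}(\Phi_\eta;\lambda,\alpha)\to\pi^*_{N,T}(\Phi;\lambda,\alpha),\qquad
\mathsf D_{N,T}(\Phi_\eta;\lambda,a)\to\mathsf D^*_{N,T}(\Phi;\lambda,a),
\]
uniformly in $\lambda\in\Lambda$ and $|\alpha|\leq\theta_0$. Here $\overline D$ is assumed disjoint from $\{|\rho|\leq1\}$, so that $\Phi_\eta\in\cP$.
\end{lemma}
\begin{proof}
Let $\chi$ be smooth and non-decreasing, zero on $(-\infty,0]$, positive and convex on $(0,1/2]$, and equal to $1$ on $[1,\infty)$. Take a Poisson set of centres $c$ with intensity $\gamma/(2\eta)$, and put
\[
W_\eta(w)=\eta^{-1}\sum_c\chi\big((\eta-|w-c|)/\eta^2\big).
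\]
The mean area of its support is $O(\eta)$.

At bounded energy, a single scatterer acts as a hard disc of radius $\eta$. Indeed, in the time variable $t/\eta^2$, the depth $\varsigma=(\eta-|w_x-c|)/\eta^2$ obeys $\varsigma''=-\eta^{-1}\chi'(\varsigma)+O(\eta)$. After a non-grazing entry, the molecule leaves within a time $O(\eta^2)$. Up to $o(1)$, its normal velocity is reversed and all other variables are unchanged.

Fix an initial point and a history on $[0,T]$ without returns. Construct a trajectory recursively: at time $t_i$, put a disc tangent to $w_{z_i}(t_i)$, with centre $c_i$, in the position where reflection rotates $u_{z_i}$ by $\vartheta_i$. As $\eta\to0$, this trajectory converges to that of the history, uniformly for the $s_i$, and away from the collision times for the $p_i$. For small $\eta$, disc $i$ is touched only in the passage that starts at $t_i$. Away from $(z_i,t_i)$ this follows from the absence of returns, and near it from transversality. So the constructed trajectory is the true one, for every configuration consisting of the $c_i$ and of other centres at distance greater than $\eta$ from the $N$ curves. Distinct histories with this property correspond to disjoint sets of configurations.

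The map $(t_i,\vartheta_i)_i\mapsto(c_i)_i$ is block triangular, with diagonal determinants $\frac12\eta|u_{z_i}|\sin(\vartheta_i/2)$. The $\eta$-neighbourhood of an arc of length $l$ has area at most $2\eta l+\pi\eta^2$. By the Poisson formula, the lower limit of the probability density of these trajectories is therefore at least
\[
\prod_i\Big(\frac14\gamma(w_{z_i})|u_{z_i}|\sin\frac{\vartheta_i}2\Big)\ \exp\Big(-\sum_x\int_0^T\dd t\,\gamma(w_x)|u_x|\Big).
\]
This is the density of the history under \eqref{S}, whose total mass is $1$. By Fatou's lemma, for almost every initial point, the trajectory converges in law in $L^2([0,T];\R^{6N})$ to the collision process.

The same argument applies to two rings, with independent initial points, that move among the same scatterers. There are no returns from one ring to the other, since collision points have absolutely continuous laws and curves have zero area. The pair thus converges to two independent copies. So, for a fixed Gaussian initial law, the average of any bounded continuous function of initial point and trajectory has vanishing variance with respect to the scatterers. We may hence select a deterministic sequence $W_\eta$ along which the joint law of initial point and trajectory converges, and the area of the support tends to zero.

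Finally, write the expectations in \eqref{finite} as integrals over the initial point. The function $W_\eta$ enters the integrands only through the trajectory, through thermodynamic constants, and through the conserved total energy. The constants converge, and the energy converges in measure as a function of the initial point. By \eqref{unif} and the conservation laws, the integrands are bounded by $C\re^{-c|\xi|^2}$. So the integrals converge. The same is true along any convergent sequence of $(\lambda,\alpha)$, which gives uniformity.
\end{proof}

\section{A light cone independent of the molecular potential}\label{seccone}

As $\eta\to0$, the dynamics becomes sensitive to arbitrarily weak influences from distant cells. To compare rings of different sizes, we need such influences to vanish exactly.

\begin{defi}
Let $\ell,b\in(0,1/2]$. The potential $V$ is $(\ell,b)$-terraced if there is a finite union $B$ of compact intervals such that $V'$ is constant on $[r-\ell,r+\ell]$ for every $r\in B$, and $\nu_\lambda(r_0\in B)\geq b$ for every $\lambda\in\Lambda$.
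\end{defi}

In this section $T$ and a terraced $V$ are fixed. All bounds are uniform in $\lambda\in\Lambda$, and in $U$ with $(U,V)\in\cP$.

Take a block of cells $1,\dots,N$ in a larger ring. Let $\xi(t)$ be the evolution on the large ring. Let $\xi'(t)$ be the evolution obtained by closing the block into a ring, with the same initial data. Call the block \emph{calm} if
\[
\int_0^T\dd t\sum_{i\text{ in the block}}\big(p_i(t)^2+p_i'(t)^2\big)\leq N^{3/2}.
\]

\begin{lemma}\label{lemcone}
For large $N$ there is a function $Z\geq0$ of the initial data in the block, with $\nu_\lambda(\re^{bZ})\leq\re^{o(N)}$, such that the following holds. If the block is calm, then $\xi(t)$ and $\xi'(t)$ agree for all $t\in[0,T]$ on an interval that contains all but at most $Z$ cells of the block.
\end{lemma}
\begin{proof}
Let $n=\lfloor N^{4/5}\rfloor$. Consider partitions $0=t_0\leq\dots\leq t_n=T$ with points in $TN^{-2}\Z$. A partition is \emph{admissible} for an evolution if, during each step, each particle of the block travels a distance at most $\ell/2$.

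In a calm block, the largest speed in the two evolutions has integral at most $|I|^{1/2}N^{3/4}$ over a time interval $I$. This is $o(1)$ on one grid interval and $o(n)$ on $[0,T]$. For large $N$, a greedy choice thus gives a partition admissible for both evolutions.

Given a partition admissible for $\xi'$, define decreasing intervals of cells, starting from $J_0=[1,N-1]$. Let $x_i$ and $y_i$ be the first and last cells of $J_i$ with $r'_x(t_i)\in B$, and set $J_{i+1}=[x_i+1,y_i-1]$. If there are fewer than two such cells, set $J_{i+1}=\emptyset$. Let $Z$ be the largest value of $N-|J_n|$ over the partitions admissible for $\xi'$, and $Z=0$ if there is none.

Suppose that the partition is admissible for both evolutions, and that they agree on $J_i$ at time $t_i$. During the next step, the links $x_i$ and $y_i$ move by at most $\ell$. They therefore exert constant forces, the same in both evolutions. The molecules $x_i+1,\dots,y_i$ and the links between them then obey a closed system of equations. By uniqueness, the evolutions agree on $J_{i+1}$ during this step. This proves the claim of agreement.

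To estimate $Z$, fix a partition and values of the $x_i,y_i$. Let $E_i$ be the event that the first $i$ steps are admissible for $\xi'$ and produce these values. We claim that the law of $\xi'(t_i)$ on $J_i$, restricted to $E_i$, is at most
\[
C^{i+1}(1-b)^{N-|J_i|}\,\nu_\lambda .
\]
This is clear for $i=0$. In the next step, the cells of $J_i$ outside $[x_i,y_i]$ must have $r\notin B$. Integrating them out gives a factor at most $(1-b)^{|J_i|-|J_{i+1}|-2}$. Given the two links $r'_{x_i}(t_i)$ and $r'_{y_i}(t_i)$, the closed system above preserves Lebesgue measure. In an admissible step, its total length, momentum and energy change by bounded amounts, because the two external forces are bounded and its end particles move by at most $\ell/2$. So its Gibbs weight changes by a bounded factor, independent of $U$ and $N$. The claim follows.

If the construction stops because $J_i$ has fewer than two cells with $r\in B$, this event costs a further factor at most $N(1-b)^{|J_i|-1}$. In all cases, a given partition and sequence of cuts has probability at most $NC^{n+2}(1-b)^{N-|J_n|}$. There are $N^{O(n)}=\re^{o(N)}$ choices of these, and $\re^b(1-b)\leq1$.
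\end{proof}

\begin{lemma}\label{lemglue}
There are $\theta_2\in(0,\theta_0/4]$, depending only on $K$, $\Lambda$ and $b$, and $\ep_N\to0$, which may depend on $T$, $V$ and $a$, such that for all $m\geq1$ and $|\alpha|\leq\theta_2$,
\[
\pi_{mN,T}(\lambda,\alpha)\leq\tfrac14\pi_{N,T}(\lambda,4\alpha)+\ep_N,\qquad
\mathsf D_{mN,T}(\lambda,a)\leq\mathsf D_{N,T}(\lambda,a)+\ep_N .
\]
\end{lemma}
\begin{proof}
Divide the large ring into $m$ blocks, and let $\xi'$ be the joint evolution of the $m$ small rings. Both $\xi$ and $\xi'$ preserve $\nu_\lambda$. Let $A$ be the set of cells outside the intervals of Lemma \ref{lemcone}, including all cells of the blocks that are not calm. Then
\[
|A|\leq\sum_{\text{blocks}}Z+N^{-1/2}\mathcal K,\qquad\mathcal K=\int_0^T\dd t\sum_i(p_i^2+p_i'^2).
\]
For a set of cells $A'$, let
\[
X_{A'}=\frac1T\int_0^T\dd t\sum_{x\in A'}\big(|\hj_\lambda(\xi_x)|+|\hj_\lambda(\xi'_x)|\big).
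\]
If $A'$ is deterministic, the Jensen and Cauchy-Schwarz inequalities and \eqref{unif} give $\E\,\re^{\theta_0X_{A'}}\leq\re^{C_1|A'|}$, with $C_1\geq1$ depending only on $K$ and $\Lambda$. The set $A$ takes at most $N^{2m}$ values. The maximum $Y$ of $(\theta_0X_{A'}-C_1|A'|)_+$ over these values thus has $\E\,\re^Y\leq1+N^{2m}$.

Put $\theta_2=\theta_0b/(4C_1)$. For $|\alpha|\leq\theta_2$,
\[
\alpha\cdot\overline{\hj_\lambda}(\xi)\leq\alpha\cdot\overline{\hj_\lambda}(\xi')+|\alpha|X_A
\leq\frac14\Big(4\alpha\cdot\overline{\hj_\lambda}(\xi')+b\sum_{\text{blocks}}Z+N^{-1/2}\mathcal K+Y\Big).
\]
Apply H\"older's inequality to the four terms. The first two are sums over independent blocks. For the third, Jensen's inequality gives $\E\exp(N^{-1/2}\mathcal K)\leq\exp(CTmN^{1/2})$ for large $N$. This proves the first bound.

For the second, let $a^{(n)}_x$ be the time average of $\iota_xa$ on a ring of $n$ cells. A block of $k\leq n$ cells fails to be calm with probability at most $\exp(Ck-ck^{3/2}/T)$. By Lemma \ref{lemcone}, outside an event of probability $C\re^{-ck}$, the bounded variable $a^{(n)}_x$ equals the corresponding variable on the ring made of the $k$ cells centred at $x$. Hence $\Cov(a^{(n)}_0,a^{(n)}_x)$ decays exponentially with the distance along the ring, uniformly in $n$. For fixed $x$, its values at $n=mN$ and $n=N$ differ by $O(\re^{-cN})$. Summing over $x$ and using \eqref{drude} gives the result.
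\end{proof}

It is essential that $\theta_2$ depends on neither $T$ nor $\ell$.

\section{Proofs of the main results}\label{secproofs}

\begin{theorem}\label{thmapprox}
Let $\Phi$ be regular, $\Lambda$ compact, and $R>1$. There is $\theta\in(0,\theta_0]$ with the following property. For every $\ep>0$ and $a_1,\dots,a_n\in\cD$, there is $\Phi'\in\cP$, equal to $\Phi$ on the balls of radius $R$, such that
\[
\Pi(\Phi';\Lambda,\theta)<\ep,\qquad\Delta(\Phi';\Lambda,a_k)<\ep\quad(k=1,\dots,n).
\]
\end{theorem}
\begin{proof}
Choose $D$ so that its unit neighbourhood lies in $\{|\rho|>R\}$.

For small $\ell$, put $c_k=R+1+6k\ell$ for $1\leq k\leq1/(12\ell)$. Modify $V'$ smoothly, by $O(\ell)$, so that it is constant on each $[c_k-2\ell,c_k+2\ell]$. Restore its integral by a bump of size $O(\ell)$ in $[R+7/4,R+2]$. The resulting $V_\ell$ equals $V$ outside $[R+1,R+2]$, and tends to $V$ in $C^1$. The set $B=\bigcup_k[c_k-\ell,c_k+\ell]$ has length tending to $1/6$. So $V_\ell$ is $(\ell,b)$-terraced, with $b$ independent of $\ell$. Set
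\[
\theta=\min(\theta_1/4,\theta_2).
\]
Given $\ep'>0$, make the following choices in order. Since \eqref{class} is strict for $\Phi$, all the potentials involved lie in $\cP$.
\begin{enumerate}
\item By Lemma \ref{lemnoise}, choose $T$, $N_0$ and $\delta$ such that $\pi^*_{N,T}(\Phi_1;\lambda,4\alpha)<\ep'$ and $\mathsf D^*_{N,T}(\Phi_1;\lambda,a_k)<\ep'$, for all $N\geq N_0$, $\|\Phi_1-\Phi\|_{C^1}<\delta$, $\lambda\in\Lambda$ and $|\alpha|\leq\theta$.
\item Choose $\ell$ with $\|V_\ell-V\|_{C^1}<\delta/2$.
\item Choose $N\geq N_0$ such that $\ep_N<\ep'$ in Lemma \ref{lemglue}, for $V_\ell$ and each $a_k$. This choice is valid for every molecular potential.
\item By Lemma \ref{lemreturn}, choose a small $W$ such that $\Phi_1=(U+W,V_\ell)$ has no returns and $\|\Phi_1-\Phi\|_{C^1}<\delta$.
\item By Lemma \ref{lemgrad}, choose $\eta$ such that $\Phi'=(U+W+W_\eta,V_\ell)$ satisfies $\pi_{N,T}(\Phi';\lambda,4\alpha)<2\ep'$ and $\mathsf D_{N,T}(\Phi';\lambda,a_k)<2\ep'$, for all such $\lambda$ and $\alpha$.
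\end{enumerate}
By Lemma \ref{lemglue}, $\pi_{mN,T}(\Phi';\lambda,\alpha)$ and $\mathsf D_{mN,T}(\Phi';\lambda,a_k)$ are at most $3\ep'$ for all $m$. As $\Phi'-\Phi$ is smooth and compactly supported, $\Phi'$ has bounded second derivatives. Lemma \ref{lemfinite} gives $\Pi\leq3\ep'$ and $\Delta^2\leq6\ep'$.
\end{proof}

Let $\Lambda_n$ be increasing compact sets whose interiors exhaust the parameter space. Let $a_1,a_2,\ldots\in\cD$ contain, for every finite interval of cells, a uniformly dense subset of the continuous compactly supported functions. This sequence is dense in $\mathcal H_0$ for every $\Phi$ and $\lambda$. Let $\mathcal O_n$ be the set of $\Phi\in\cP$ such that
\[
\Pi(\Phi;\Lambda_n,\theta)<\re^{-n/\theta}\ \text{ for some }0<\theta\leq\min(1,\theta_0(\Lambda_n)),\qquad
\max_{k\leq n}\Delta(\Phi;\Lambda_n,a_k)<\frac1n .
\]
It is open by Lemma \ref{lemusc}. It is dense by Lemma \ref{lemdense} and Theorem \ref{thmapprox}, because $R$ is arbitrary and $\ep$ is chosen after $\theta$. We define the residual set
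\[
\mathcal R=\bigcap_{n\geq1}\mathcal O_n .
\]

\begin{proof}[Proof of Theorem \ref{thmeuler}]
For large $n$, the profile has values in $\Lambda_n$, and $n>Mt_0$. Since $\Phi\in\mathcal O_n$, Lemma \ref{lemyau} gives
\[
\limsup_{N\to\infty}N^{-1}\mathrm H(f^N_t|\nu^N_t)\leq\re^{-(n-Mt_0)/\theta}\leq\re^{-(n-Mt_0)}.
\]
Let $n\to\infty$. Under the product measure $\nu^N_t$, a fixed deviation of the empirical fields has exponentially small probability. By the entropy inequality, its probability under $f^N_t$ tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcharges}]
For every $\lambda$, each $a_k$ lies in the closure of $L\cD+\spa q$. This closure is therefore $\mathcal H_0$. As $q\perp L\cD$ and $\mathsf C$ is invertible, Point I follows.

By Point I, for every $\ep>0$ there is $g\in\cD$ with $\|a-\mathbb Pa-Lg\|_0<\ep$. For any local $a'\in L^2(\nu_\lambda)$, the $L^2$ norm of $\mathcal F_s(a')$ does not depend on $s$, and tends to $\|a'\|_0$. Moreover,
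\[
\int_0^t\dd s\,\mathcal F_s(Lg)=N^{-1}\big(\mathcal F_t(g)-\mathcal F_0(g)\big)\to0 .
\]
This proves the first limit of Point II, uniformly for bounded $t$. We apply it to $j$, for which $\mathbb Pj=\mathsf A(q-\mathsf q)$. With \eqref{cont}, we obtain in $L^2$
\[
\mathcal F_t(q)-\mathcal F_0(q)=2\pi\ri m\int_0^t\dd s\,\mathcal F_s(j)+o(1)=2\pi\ri m\,\mathsf A\int_0^t\dd s\,\mathcal F_s(q)+o(1).
\]
Gronwall's inequality gives the second limit.
\end{proof}

\section{Discussion}\label{secdisc}

For generic chains of molecules, we have derived the Euler equations from Newton's equations, and identified the space of ballistic waves. We close with some comments on the scope of these results.

\medskip\noindent
\emph{1. The full ergodic hypothesis is not needed, and we have not proved it.} Stationary states that never produce large deformations of a molecule are not excluded. They lie at a positive entropy distance from equilibrium, and so only affect the constant in Gronwall's inequality. This is why modifications of the potential near infinity are sufficient.

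\medskip\noindent
\emph{2. There is no conflict with KAM theory.} Generic smooth Hamiltonians with finitely many degrees of freedom are not ergodic \cite{MM}. We never use ergodicity of a finite ring on its energy shells, and invariant tori at low energy are compatible with both theorems.

\medskip\noindent
\emph{3. The proof gives no useful rate.} The relaxation that we exhibit is driven by very rare configurations, and acts on enormous scales. For potentials such as the quartic one, much faster mechanisms are expected to operate. Proving either theorem for a given polynomial potential remains open.

\medskip\noindent
\emph{4. The molecular structure is used twice.} It provides a two-dimensional space of shapes, in which scatterers can be dilute. It also allows the currents to be measured on the links, where forces stay under control. Monatomic chains with a pair potential lack both features. Finite-range quantum spin chains, the main application in \cite{Doyon}, have only finitely many coupling constants, and the method does not reach them.

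\medskip\noindent
\emph{5. Shocks and higher dimensions remain open.} As in \cite{OVY}, the relative entropy method requires a smooth solution. The exact cuts of Section \ref{seccone} are specific to one dimension, and another argument would be needed for gases or crystals in three dimensions.

\end{document}
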